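\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mQ}{\mathbb{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\ord}{ord}

\title{Hypersurfaces, their secant curves and algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 11G35, 14J70}
\keywords{Algebraic points, hypersurfaces, complete intersections}

\begin{document}

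\begin{abstract}
Let $X$ be a smooth hypersurface of dimension $n$ and degree $d>n$ over a number field. We show that, outside a proper closed subset and with finitely many exceptions, its points of degree at most $(d-n)^2/12$ lie on secant curves of small degree. For large $d$, the least degree of a potentially dense set of points is between $d-n$ and $d-1$. We determine it for every smooth surface of degree $d\geq14$. For every smooth complete intersection of large multidegree, this least degree is asymptotic to the degree of the variety.

These statements rest on the Bombieri--Lang conjecture, proofs of which were released in December 2026. The geometric theorem to which we apply it does not depend on that conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The result}

Corvaja and Zucconi \cite{CZ} proved that quadratic points are potentially dense on every smooth quartic surface. They also pointed out that in general no map of degree two onto the plane accounts for these points. This raises two questions about an arbitrary variety $X$ over a number field $k$. How small can the degree of a dense set of algebraic points be, and where do the points of small degree come from? We write $\den(X)$ for the least $\delta$ such that, for some finite extension $K/k$, the closed points of degree $\delta$ are Zariski dense in $X_K$.

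Much is known for curves. Harris and Silverman \cite{HS} treated quadratic points. Debarre and Klassen \cite{DK} showed that, on a smooth plane curve of degree $d\geq8$, all but finitely many points of degree less than $d$ are cut out by lines through a rational point. Smith and Vogt \cite{SV} went on to curves on other surfaces. These proofs apply Faltings' theorem inside the Jacobian, which has no counterpart for hypersurfaces of higher dimension. The closest result we know in higher dimension is that of Chen, Church, Pasten and Vogt \cite{CCPV}, who use Vojta's conjecture to describe the dense sets of quadratic points on double covers of projective space.

We answer both questions for smooth hypersurfaces of large degree. Our Diophantine input is the Bombieri--Lang conjecture, in the following form.

\begin{itemize}[leftmargin=3.2em]
\item[(BL)] \emph{A geometrically integral variety of general type over a number field $k$ has a dense open subset $U$ such that $U(K)$ is finite for every finite extension $K/k$.}
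\end{itemize}

This is contained in Theorem~C(i) of the recent preprint \cite{OAI}, which we quote from \cite[\S2]{De}. Another proof of the conjecture has been announced by Alp\"oge and a collaborator. We have not checked these proofs. \emph{Theorems~\ref{Th:A}, \ref{Th:B} and \ref{Th:C} depend on {\rm(BL)}}, and a reader who does not yet regard it as established should read them as conditional.

\begin{bigthm}\label{Th:A}
Let $X\subset\mP^{n+1}$ be a smooth hypersurface of degree $d>n\geq 1$ over a number field $k$. There is a proper closed subset $W\subset X$ with the following property. For every finite extension $K/k$, all but finitely many closed points of $(X\setminus W)_K$ of degree $\delta\leq(d-n)^2/12$ lie on a curve $C\subset\mP^{n+1}_K$ which meets $X$ in a finite set and whose degree $e$ satisfies
\begin{equation}\label{eq:e}
e<\sqrt\delta,\qquad e(d-n+1-2e)\leq\delta\leq ed.
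\end{equation}
\end{bigthm}

The set $W$ does not depend on $K$. By \eqref{eq:e}, the small degrees of dense sets of points cluster just below the multiples of $d$. For instance, if $d\geq n+24$, then outside $W$ all but finitely many points of degree less than $2(d-n-3)$ lie on a line defined over $K$, and so have degree at most $d$. A closer look at these lines gives the least degree.

\begin{bigthm}\label{Th:B}
Let $X\subset\mP^{n+1}$ be a smooth hypersurface of degree $d\geq\max(n+12,\,2n+3)$ over a number field. Then
\[d-n\leq\den(X)\leq d-1.\]
For a surface of degree $d\geq14$, we have $\den(X)=d-2$ if and only if $X_{\bar k}$ contains an integral curve of geometric genus $\leq1$, or an integral curve of geometric genus $2$ which lies in no plane.
\end{bigthm}

Every smooth quartic surface contains curves of genus one, and this is how \cite{CZ} obtains points of degree $d-2=2$. Theorem~\ref{Th:B} says that in large degree there is just one further way to reach $d-2$, through the Jacobian of a curve of genus two. It says nothing on whether $\den(X)=1$ for all quartic surfaces, which we leave open.

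On any projective variety, linear sections give $\den(X)\leq\deg X$. For complete intersections nothing does substantially better. No genericity is assumed.

\begin{bigthm}\label{Th:C}
Let $X\subset\mP^N$ be a smooth complete intersection of positive dimension over a number field $k$, of type $(d_1,\dots,d_c)$ with all $d_i\geq36N^4$. There is a proper closed subset $W\subset X$ such that, for every finite extension $K/k$, only finitely many closed points of $(X\setminus W)_K$ have degree less than
\begin{equation}\label{eq:prod}
\prod_{i=1}^c\left(d_i-5N^2\sqrt{d_i}\right).
\end{equation}
In particular $\den(X)/\deg X\to1$ when $N$ is fixed and $\min d_i\to\infty$.
\end{bigthm}

A dense set of points of degree $\delta$ yields a subvariety of $\Sym^\delta X$ with dense rational points whose cycles sweep out $X$. The three theorems follow from a geometric statement on such \emph{moving families} (Definition~\ref{def:moving}), whose proof does not use (BL).

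\begin{bigthm}\label{Th:D}
Let $Z$ be a moving family of degree $\delta$ on $X$ which is not of general type.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $X$ is as in Theorem~\ref{Th:A} and $\delta\leq(d-n)^2/12$, then the generic cycle of $Z$ lies on a curve defined over $k(Z)$ which meets $X$ in a finite set and whose degree $e$ satisfies \eqref{eq:e}.
\item If $X$ is as in Theorem~\ref{Th:C}, then $\delta$ is at least the product \eqref{eq:prod}.
\end{enumerate}
\end{bigthm}

Rational and uniruled $Z$ are the subject of the theory of measures of irrationality. There Mumford's trace of canonical forms \cite{Mu} leads to a Cayley--Bacharach condition on the cycles \cite{LP,BCD,BDELU}. In this way Bastianelli, Cortini and De Poi \cite{BCD} bound the degree of irrationality of a hypersurface below by $d-n$, and our use of focal points comes from that work. Chen, Church and Zhao \cite{CCZ} prove a bound like \eqref{eq:prod} for the covering gonality of a general complete intersection. We follow them in applying the method of Angehrn and Siu \cite{AS} to many points at once. Subvarieties of symmetric powers are studied by other means in \cite{CCR}.

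Arithmetic forces us to allow parameter spaces such as abelian varieties and K3 surfaces, on which the trace need not vanish. We show, using a theorem of Campana and P\u aun \cite{CP}, that if $Z$ is not of general type then the kernel of the trace is constant along some curves in $Z$. This ties the Cayley--Bacharach condition to a pair of cycles (Section~\ref{sec:fam}). Treating the pair as a set of $2\delta$ points would lose a factor of two. We avoid the loss by showing that one of the two cycles can be removed at small cost. This is done with Hilbert functions in Section~\ref{sec:hyp}, and with multiplier ideals in Section~\ref{sec:ci}.

The following example shows that $W$ is needed in Theorem~\ref{Th:A}, and that the range of $\delta$ has the right order of magnitude.

\begin{example}
Let $X$ be the surface $x^d-y^d=z^d-w^d$ over $\mQ$. It contains the line $x=y$, $z=w$, which has infinitely many points of each degree and so must lie in $W$. Now fix a rational point $p$ on this line. A smooth plane section through $p$ has genus $g$ with $2g<d^2$. By Riemann--Roch and Hilbert irreducibility, applied to $|\delta p|$, it has infinitely many points of each degree $\delta\geq d^2$. Hence the points of each such degree are dense in $X$, whereas \eqref{eq:e} forces $\delta<d^2$.
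\end{example}

\section{Families of closed points}\label{sec:fam}

We fix an embedding of the number field $k$ in $\mC$. In this section $X\subset\mP^N$ is any smooth, projective, geometrically integral $k$-variety of dimension $n\geq1$.

\subsection{Generic points}
A complex point of an integral $k$-variety is \emph{generic} if it lies in no proper closed subset defined over $k$. Any two generic points are conjugate under $\mathrm{Aut}(\mC/k)$. Since $k$ is countable, a holomorphic disc through a generic point has only countably many non-generic points. For the same reason, a complex subvariety lying in no proper closed $k$-subset contains a generic point.

Let $\alpha(X)$ be the least degree of an integral curve $C\subset X_\mC$ through a generic point. Slicing by hyperplanes shows that every positive-dimensional subvariety through a generic point has degree at least $\alpha(X)$.

A curve $C$ through a generic point is a generic member of a family of curves covering $X$. Hence the normal sheaf of its normalisation $f\colon\widetilde C\to X$ is generically generated by global sections. Taking determinants gives an injection
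\begin{equation}\label{eq:adj}
f^*K_X\hookrightarrow K_{\widetilde C}.
\end{equation}

\subsection{Moving families and linked discs}
Let $\Sym^\delta_0X\subset\Sym^\delta X$ be the open set of reduced cycles. For a subvariety $Z$ of it, the incidence scheme
\[I_Z=\{(z,x)\in Z\times X\mid x\in z\}\]
is finite \'etale of degree $\delta$ over $Z$.

\begin{defn}\label{def:moving}
A \emph{moving family of degree $\delta$} is a smooth, integral, locally closed $k$-subscheme $Z\subset\Sym^\delta_0X$ such that $I_Z$ is connected and dominates $X$. It is \emph{of general type} if a smooth projective model of a component of $Z_\mC$ is of general type.
\end{defn}

Thus the cycle over a generic point of $Z$ is a single Galois orbit over $k(Z)$, and it consists of generic points of $X$.

\begin{defn}
A \emph{linked disc of degree $\delta$} consists of a disc $T\subset\mC$ centred at $0$ and non-constant holomorphic maps $x_1,\dots,x_\delta\colon T\to X(\mC)$ with the following properties. Each set $\Gamma_t=\{x_1(t),\dots,x_\delta(t)\}$ has $\delta$ elements, and the points of $\Gamma_0$ are generic. Moreover, for every $t$, a section of $K_X$ which vanishes on $\Gamma_0$ and at $\delta-1$ points of $\Gamma_t$ vanishes on all of $\Gamma_t$.

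We let $\mu(X)$ be the least degree of a linked disc.
\end{defn}

\begin{lem}\label{lem:mu}
We have $\mu(X)\leq\alpha(X)$.
\end{lem}
\begin{proof}
Take a curve $C$ of degree $\alpha(X)$ through a generic point. A general pencil of hyperplanes gives a map $g\colon\widetilde C\to\mP^1$ of that degree. Let $\Gamma_t$ run through the fibres of $g$ near a very general one, so that \eqref{eq:adj} is an isomorphism at their points. By the residue theorem, $\sum_{x\in\Gamma_t}(\omega/dg)(x)=0$ for every holomorphic $1$-form $\omega$ on $\widetilde C$. Hence these fibres form a linked disc.
\end{proof}

\subsection{The kernel of the trace}

\begin{prop}\label{prop:trace}
Let $Z$ be a moving family which is not of general type. Through each generic point of $Z$ there is a holomorphic disc whose cycles form a linked disc.
\end{prop}
\begin{proof}
Let $\overline Z$ be a smooth projective compactification of the component of $Z_\mC$ containing the given generic point $z_0$. Locally on $Z(\mC)$ the cycles are given by holomorphic maps $x_1,\dots,x_\delta$ to $X$. For $\omega\in H^0(X_\mC,K_X)$ put
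\[\tau(\omega)=\sum_i x_i^*\omega .\]
This is the trace of a holomorphic $n$-form on a smooth compactification of $I_Z$. It therefore extends to a section of $\Omega^n_{\overline Z}$ (see \cite{Mu}).

Let $\mathcal F\subset\Omega^n_{\overline Z}$ be the subsheaf generated by these sections, and let $\rho$ be its rank. Consider the rational map to a Grassmannian
\[\varphi\colon z\longmapsto\{\omega\in H^0(X_\mC,K_X)\mid\tau(\omega)(z)=0\}.\]
As a map on $Z$ it is defined over $k$.

Suppose that $\varphi$ is generically finite. Since $\dim Z\geq n\geq1$, we have $\rho>0$. The Pl\"ucker coordinates of $\varphi$ are sections of the line bundle $L=(\bigwedge^\rho\mathcal F)^{\vee\vee}$, so $L$ is big. Also
\[L\hookrightarrow\textstyle\bigwedge^\rho\Omega^n_{\overline Z}\hookrightarrow(\Omega^1_{\overline Z})^{\otimes n\rho}.\]
By \cite[Theorem~7.11]{CP}, a smooth projective variety is of general type as soon as a tensor power of its cotangent bundle contains a big line bundle. This contradicts the hypothesis.

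Hence the fibre of $\varphi$ through $z_0$ is smooth and of positive dimension at $z_0$. Pull back $\ker d\varphi$ to a dense open subset of the integral scheme $I_Z$. The differential of $I_Z\to X$ does not vanish identically on it, because $(x_1,\dots,x_\delta)$ is an immersion. The points of $I_Z$ over $z_0$ are generic. Therefore \emph{each} $dx_i$ is non-zero on $\ker d\varphi$ at $z_0$, and each $x_i$ is a submersion near $z_0$.

We can thus choose a small disc $t\mapsto z_t$ in the fibre of $\varphi$ on which no $x_i$ is constant. If $\omega$ vanishes on $\Gamma_0$, then $\omega\in\varphi(z_0)=\varphi(z_t)$. If it also vanishes at $x_j(z_t)$ for all $j\neq i$, then $x_i^*\omega$ vanishes at $z_t$. As $x_i$ is a submersion, $\omega$ vanishes at $x_i(z_t)$.
\end{proof}

\section{The hypersurface}\label{sec:hyp}

\subsection{The Hilbert function of a Galois orbit}
Let $\Gamma\subset\mP^N$ be a finite set, and let $h$ be the first difference of its Hilbert function. Thus $\sum_jh(j)=|\Gamma|$, and $h(j)=0$ implies $h(j+1)=0$. We use two facts.
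\begin{enumerate}[label=(\alph*)]
\item If $h(j)\leq j$, then $h(j+1)\leq h(j)$. This is a case of Macaulay's bound.
\item If $1\leq h(j+1)=h(j)\leq j$, then the forms of degree $\leq j$ vanishing on $\Gamma$ generate a saturated $j$-regular ideal. It defines a scheme of dimension one and degree $h(j)$. See \cite[Lemma~1.4, Proposition~1.6, Theorem~3.6]{BGM}, or the survey \cite{Mi}.
\end{enumerate}

\begin{lem}\label{lem:hilb}
Let $\Gamma\subset\mP^N$ be a Galois orbit of $\delta$ points over a field $F$ of characteristic zero. Suppose that it fails to impose independent conditions on forms of degree $m\geq0$. Let $e$ be the least degree of a reduced curve over $F$ containing $\Gamma$. Then
\[\delta\geq i(m+3-i)\qquad\text{for }1\leq i\leq e.\]
\end{lem}
\begin{proof}
Suppose that $1\leq h(j+1)=h(j)\leq j$, and let $V$ be the $F$-scheme given by (b). By regularity, the forms of degree $j-1$ surject onto $H^0(\sO_V(j-1))$. If all points of $\Gamma$ were isolated in $V$, they would impose independent conditions in degree $j-1$, contrary to $h(j)>0$. So one point of $\Gamma$ lies on the one-dimensional part of $V$, and by conjugation all do. It follows that $h(j)\geq e$.

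Together with (a), this shows that if $h(j)<\min(j+1,e)$, then $h$ decreases strictly from $j$ on until it vanishes. In that case $h(j+h(j))=0$. By hypothesis $h(m+1)>0$, so $j+h(j)\geq m+2$. We conclude that
\[h(j)\geq\min(j+1,\ e,\ m+2-j)\qquad\text{for all }j\geq0.\]
For $1\leq a\leq e$ there are therefore at least $m+4-2a$ indices $j$ with $h(j)\geq a$. Summing over $a\leq i$ gives the claim.
\end{proof}

\subsection{The secant curve -- Proof of Theorem~\ref{Th:D}(1)}
Put $u=d-n$, so that $K_X=\sO_X(u-2)$. As $1\leq\delta\leq u^2/12$, we have $u\geq4$. For a curve of degree $b$ and geometric genus $g$ through a generic point, \eqref{eq:adj} gives $(u-2)b\leq2g-2\leq b(b-3)$. Thus
\begin{equation}\label{eq:alpha}
\alpha(X)\geq u+1.
\end{equation}

Take the linked disc of Proposition~\ref{prop:trace}. We shall use the following observation twice.

\begin{itemize}[leftmargin=2.5em]
\item[$(*)$] \emph{If a form $B$ of degree $s\leq u-2$ vanishes on $\Gamma_0$ but not identically on $x_1(T)$, then $\Gamma_0$ fails to impose independent conditions in degree $u-2-s$.}
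\end{itemize}

Indeed, choose $t$ such that $z_t$ is generic and $B(x_1(t))\neq0$. Let $A$ be a form of degree $u-2-s$ vanishing at $x_2(t),\dots,x_\delta(t)$. Then $AB$ is a section of $K_X$, and it must vanish at $x_1(t)$. Hence so does $A$. This proves the assertion for $\Gamma_t$, and $\Gamma_0$ is conjugate to $\Gamma_t$.

Let $s$ be the least integer with $\binom{s+2}2>\delta$. Then $s(s+1)\leq2\delta$, so $s<u/\sqrt6$. By \eqref{eq:alpha}, the Zariski closure of $x_1(T)$ contains an integral curve of degree greater than $s$. Projecting that curve birationally to the plane, we see that it imposes at least $\binom{s+2}2>\delta$ conditions on forms of degree $s$. So a form $B$ as in $(*)$ exists.

Let $C$ be a reduced curve over $k(Z)$ of least degree $e$ containing $\Gamma_0$. Apply Lemma~\ref{lem:hilb} with $m=u-2-s$. If $e\geq\lfloor(m+3)/2\rfloor$, then
\[\delta\geq\frac{(m+2)^2}4=\frac{(u-s)^2}4>\frac{u^2}4\Bigl(1-\frac1{\sqrt6}\Bigr)^2>\frac{u^2}{12},\]
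which is false. So $2e<m+3$, and the lemma gives $\delta\geq e(m+3-e)>e^2$. In particular $e<u/3$.

By minimality, every geometric component of $C$ meets $\Gamma_0$. By \eqref{eq:alpha}, none of them lies in $X$. Thus $C\cap X$ is finite, and $\delta\leq ed$ by B\'ezout's theorem.

It also follows that $x_1(T)\not\subset C$. As a set, $C$ is an intersection of hypersurfaces of degree $e$, namely of cones over it. Hence $(*)$ applies with $s=e$. Lemma~\ref{lem:hilb}, with $m=u-2-e$, now gives $\delta\geq e(u+1-2e)$. \qed

\begin{rmk}
If $\delta=2$ and $u\geq4$, then $(*)$ applies with $s=1$ and gives a contradiction. So, by (BL), quadratic points are never dense when $d\geq n+4$. In particular, the theorem of \cite{CZ} on quadratic points fails for every smooth surface of degree $\geq6$.
\end{rmk}

\subsection{Focal points}
The case $e=1$ requires one more fact.

\begin{lem}\label{lem:focal}
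Let $Z$ be a geometrically integral moving family on a smooth hypersurface $X\subset\mP^{n+1}$. Suppose that its generic cycle $\Gamma$ lies on a line $\ell\not\subset X$ defined over $k(Z)$, and write $X|_\ell=\Gamma+\Gamma'$. Then the lines of the family sweep out a dense subset of $\mP^{n+1}$. If no point of $\Gamma'$ is generic in $X$, then $\deg\Gamma'\leq n$.
\end{lem}
\begin{proof}
The closure of the union of the lines is irreducible and contains $X$ strictly. This proves the first assertion.

Let $z\in Z(\mC)$ be generic. Choose a germ of an $n$-dimensional submanifold of $Z(\mC)$ at $z$ such that the map $\psi$ from the total space of its lines to $\mP^{n+1}$ is \'etale at some point of $\ell_z$. The Jacobian of $\psi$ restricts on $\ell_z$ to a non-zero section of $\det N_{\ell_z/\mP^{n+1}}=\sO(n)$. It is enough to show that this section vanishes to order at least $a$ at each point $p$ of multiplicity $a$ in $\Gamma'_z$.

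The point $p$ varies holomorphically with $z$. As $z$ is generic and $p$ is not, the resulting map to $X$ has constant rank less than $n$ near $z$. So there are local coordinates $f_1,\dots,f_{n+1}$ on $\mP^{n+1}$ such that $X=(f_1=0)$ and $f_2$ vanishes on the image of this map. Let $v$ be a coordinate along the lines which vanishes on the section $p$. Then $v^a$ divides $\psi^*f_1$, and $v$ divides $\psi^*f_2$. Hence $v^a$ divides $\psi^*(df_1\wedge df_2)$, and therefore it divides the Jacobian.
\end{proof}

\section{The complete intersection}\label{sec:ci}

Let $Y$ be a smooth, projective, geometrically integral $k$-variety of dimension $m\geq2$, with hyperplane class $H$. We work on $Y_\mC$. An effective $\mQ$-divisor $\Theta$ is called klt or lc at a point if the pair $(Y,\Theta)$ is so. We denote by $\Nklt(\Theta)$ the locus where it is not klt, which is the zero locus of its multiplier ideal. At a point of $\Nklt(\Theta)$ where $\Theta$ is lc, there is a unique minimal lc centre \cite[Proposition~1.5]{Ka}. An effective $\mQ$-divisor $D$ has \emph{weight} $w$ if $D\equiv wH$.

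\subsection{Cutting down log canonical centres}
We need the inductive step of \cite{AS} for many points, as in \cite{CCZ}, and in the presence of a boundary. We include the proof.

Fix an effective $\mQ$-divisor $\Delta$ and a non-empty set $\Sigma$ of at most $\delta$ points at which $\Delta$ is klt. Let $\Sigma_D$ be the set of points of $\Sigma$ at which $\Delta+D$ is lc. We say that $D$ \emph{has centre} $V$, where $V$ is irreducible, if:
\begin{itemize}
\item $\Sigma\subset\Nklt(\Delta+D)$ and $\Sigma_D\neq\emptyset$;
\item $\Nklt(\Delta+D)$ coincides with $V$ near each point of $\Sigma_D$.
\end{itemize}
By convention, $D=0$ has centre $Y$. A centre always meets $\Sigma$.

\begin{lem}\label{lem:cut}
Let $D$ have weight $w$ and centre $V$ of dimension $q\geq1$. For every $\theta>q(\delta/\deg V)^{1/q}$ there is a divisor $D'$ of weight less than $w+\theta$ with centre $V'\subsetneq V$.
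\end{lem}
\begin{proof}
Fix a rational number $\theta'$ with $q(\delta/\deg V)^{1/q}<\theta'<\theta$, and write $\Sigma_D=\{y_1,\dots,y_p\}$. Let $l$ be large and divisible. By counting conditions, for any $p$ smooth points of $V$ there is a non-zero section of $\sO_V(l\theta'H)$ with multiplicity greater than $lq$ at each of them.

\smallskip
\emph{Step 1. There is a divisor $B$ of weight $\theta'$ such that, for all small $\eta>0$, the locus $\Nklt(\Delta+(1-\eta)D+B)$ contains $\Sigma_D$ and is a proper closed subset of $V$ near $\Sigma_D$.}

If $V=Y$, take $1/l$ times the divisor of such a section for the points $y_i$.

Otherwise choose a log resolution of $\Delta+D$ carrying a divisor $E$ of log discrepancy zero with image $V$. Choose a smooth dense open set $V^\circ\subset V$ over which $E\to V$ is smooth, and over which no component of a fibre lies in another component of the crepant pull-back of $\Delta+D$.

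Take a smooth pointed curve $(S,0)$ and maps $y_i\colon S\to V$ with $y_i(0)=y_i$ and $y_i(s)\in V^\circ$ for $s\neq0$. After shrinking $S$, there is an algebraic family of non-zero sections $b_s$ of $\sO_V(l\theta'H)$, $s\in S$, with multiplicity greater than $lq$ at each $y_i(s)$ when $s\neq0$. Lift this family to $Y$, and add to the lifts one fixed general section of the globally generated sheaf $\mathcal I_V(l\theta'H)$. Let $B_s$ be $1/l$ times the resulting divisor, and put $B=B_0$.

For $s\neq0$, the restriction to $E$ of the pull-back of $B_s$ has multiplicity greater than $q$ along the fibre over $y_i(s)$. This fibre has codimension $q$ in $E$. By adjunction on $E$, the divisor $\Delta+D+B_s$ is not lc at $y_i(s)$. Since $S$ is uncountable, there is one rational $\eta>0$ such that $\Delta+(1-\eta)D+B_s$ is not klt at any $y_i(s)$, for infinitely many $s$. By semicontinuity \cite[Corollary~9.5.39]{La} the same holds for $s=0$. It then holds for all smaller $\eta$.

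Away from $V$, the divisor $lB$ is a general member of a free linear system, so $B$ creates no new non-klt points there \cite[Example~9.2.29]{La}. At a general point of $V$, the divisor $\Delta+(1-\eta)D$ is klt and $B$ is absent. This completes Step~1.

\smallskip
Take $\eta$ so small that $\Delta+(1-\eta)D$ is still not lc at the points of $\Sigma\setminus\Sigma_D$. It is klt at the points of $\Sigma_D$. Let $\gamma\in(0,1]$ be the largest of the log canonical thresholds of $B$ with respect to it at those points, and put $D_1=(1-\eta)D+\gamma B$. Then $\Sigma\subset\Nklt(\Delta+D_1)$ and $\emptyset\neq\Sigma_{D_1}\subset\Sigma_D$. For $y\in\Sigma_{D_1}$, the minimal lc centre $V_y$ of $\Delta+D_1$ at $y$ is strictly contained in $V$.

\smallskip
\emph{Step 2. An arbitrarily small perturbation of $D_1$ has one of the $V_y$ as its centre.}

Let $V'$ be maximal among the $V_y$, and let $\Sigma'=\{y\mid V_y=V'\}$. A centre $V_y\neq V'$ cannot meet $\Sigma'$, since it would then contain $V'$. Add to $D_1$ a small multiple of a hypersurface section which contains all these $V_y$ and avoids $\Sigma'$. We get a divisor $D_2$ with $\Sigma_{D_2}=\Sigma'$, equal to $D_1$ near $\Sigma'$.

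Finitely many lc centres of $\Delta+D_2$ meet $\Sigma'$, and they all contain $V'$. Choose a hypersurface section $G$ containing $V'$ and none of the others. Take a log resolution of $\Delta+D_2+G$ on which some divisor of log discrepancy zero for $\Delta+D_2$ has image $V'$. Let $\nu$ be the minimum of $\ord_ED_2/\ord_EG$ over all such divisors $E$ on the resolution, and put
\[D'=(1-\varepsilon)D_2+\varepsilon\nu G .\]
Since $\Delta$ is klt on $\Sigma'$, we have $\ord_ED_2>0$ for every $E$ of log discrepancy zero whose image meets $\Sigma'$. So, for small rational $\varepsilon>0$, the divisor $\Delta+D'$ is lc near $\Sigma'$ with non-klt locus $V'$. It remains not lc at the other points of $\Sigma$. Its weight is less than $w+\theta$ if the perturbations are small enough.
\end{proof}

\subsection{Divisors of large degree}

\begin{prop}\label{prop:div}
Let $X\in|dH|$ be a smooth divisor on $Y$, defined over $k$, with $d\geq36m^4$. Then
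\[\mu(X)\geq\bigl(d-5m^2\sqrt d\bigr)\,\alpha(Y).\]
\end{prop}
\begin{proof}
Take a linked disc on $X$ of degree $\delta=\mu(X)$. By Lemma~\ref{lem:mu}, $\delta\leq\alpha(X)$. Put
\[\beta=\min(\alpha(X),\alpha(Y)),\qquad\lambda=\delta/\beta,\qquad A=m^2(1+\sqrt\lambda).\]

Let $V\subset Y_\mC$ be a positive-dimensional subvariety through a generic point of $X$. We claim that $\deg V\geq\beta$. This is clear if $V\subset X$. Otherwise, an irreducible closed $k$-subset containing $V$ contains $X$ strictly, and so equals $Y$. Then $V$ passes through a generic point of $Y$, and $\deg V\geq\alpha(Y)$.

Consequently, if $\Sigma$ consists of generic points of $X$, Lemma~\ref{lem:cut} applies with $\theta=q(1+\sqrt\lambda)$ when $q\geq2$, and with $\theta=\lambda+1$ when $q=1$. Starting from $D=0$, we reach a centre of dimension at most one with weight less than $A$. We reach a point with weight less than $A+\lambda+1$.

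We first remove $\Gamma_0$. Take $\Sigma=\Gamma_0$ with zero boundary, and stop when the centre has dimension at most one. If it is a curve contained in $X$, cut once more. Such a curve has degree at least $\alpha(X)\geq\delta$, so $\theta=2$ is enough for this step. We obtain a divisor $\Delta$ of weight less than $A+2$ whose centre is a point or a curve not contained in $X$. Thus $\Gamma_0\subset\Nklt(\Delta)$, and some $x_i(0)$ is an isolated point of $\Nklt(\Delta)\cap X$.

Since $x_i$ is not constant, $\Delta$ is klt at $x_i(t)$ for all small $t\neq0$. Fix such a $t$ for which the points of $\Gamma_t$ are generic. Now run the process to the end with boundary $\Delta$ and with the non-empty set $\Sigma=\Gamma_t\setminus\Nklt(\Delta)$. We obtain a divisor $D$ of weight less than $A+\lambda+1$. The locus $\Nklt(\Delta+D)$ contains $\Gamma_0\cup\Gamma_t$, and it has an isolated point $x\in\Gamma_t\setminus\Gamma_0$.

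Suppose that $d\geq2A+\lambda+3$. Then $dH-\Delta-D$ is ample. Nadel vanishing \cite[Theorem~9.4.8]{La} gives a section of $K_Y+dH$ which is non-zero at $x$ and vanishes on the rest of $\Nklt(\Delta+D)$. Its restriction to $X$ is a section of $K_X$, and this contradicts the definition of a linked disc.

So $d<\lambda+2m^2(1+\sqrt\lambda)+3$. Considering separately $\lambda\leq d$ and $\lambda>d$, we get $\lambda\geq d-5m^2\sqrt d$, which is at least $d/6>1$. Hence $\alpha(X)\geq\delta>\beta$. This forces $\beta=\alpha(Y)$, and the proposition follows.
\end{proof}

\subsection{A flag of complete intersections -- Proof of Theorem~\ref{Th:D}(2)}
Let $F_1,\dots,F_c$ be equations of $X$, ordered so that $d_1\leq\dots\leq d_c$. We construct smooth $k$-varieties
\[X=X_1\subset X_2\subset\dots\subset X_{c+1}=\mP^N,\qquad X_j=(F_j=\dots=F_c=0),\]
by descending induction on $j$. Given $X_{j+1}$, replace $F_j$ by $F_j+\sum_{i<j}G_iF_i$, where $G_i$ is a general form of degree $d_j-d_i$ over $k$. On $X_{j+1}$, the linear system spanned by these forms has base locus $X$. So $X_j$ is smooth outside $X$ by Bertini's theorem. It is smooth along $X$ because $dF_1,\dots,dF_c$ are independent there.

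Lemma~\ref{lem:mu} and Proposition~\ref{prop:div} give
\[\alpha(X_j)\geq\mu(X_j)\geq\bigl(d_j-5N^2\sqrt{d_j}\bigr)\,\alpha(X_{j+1}).\]
As $\alpha(\mP^N)=1$, the number $\mu(X)$ is at least the product \eqref{eq:prod}. Finally $\delta\geq\mu(X)$ by Proposition~\ref{prop:trace}. \qed

\section{Proof of Theorems~\ref{Th:A} and \ref{Th:C}}

Only finitely many degrees are involved, so we fix one of them, $\delta$. By Noetherian induction, $\Sym^\delta_0X$ is a finite union of smooth, integral, locally closed $k$-subschemes $Z$, each of one of the following kinds.
\begin{enumerate}[label=(\roman*)]
\item The scheme $I_Z$ is disconnected.
\item The scheme $I_Z$ does not dominate $X$.
\item The set $Z(K)$ is finite for every finite extension $K/k$.
\item (For Theorem~\ref{Th:A} only.) There is a flat family of curves over $Z$, of degree $e$ as in \eqref{eq:e}, such that each curve contains the corresponding cycle and meets $X$ in a finite set.
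\end{enumerate}
Indeed, it suffices to find a dense open subset of one of these kinds in each smooth integral $Z$. If neither (i) nor (ii) holds, then $Z$ is a moving family. If it is of general type, we get (iii) from (BL), applied over the algebraic closure of $k$ in $k(Z)$. If it is not, then for Theorem~\ref{Th:A} we get (iv) by spreading out the curve of Theorem~\ref{Th:D}(1). For Theorem~\ref{Th:C} this last case is excluded by Theorem~\ref{Th:D}(2).

Let $W$ be the closure of the union of the images of $I_Z$, for the strata of kind (ii). A closed point of $X_K$ of degree $\delta$ gives a $K$-point of some stratum $Z$, over which the fibre of $I_Z$ is connected. So $Z$ is not of kind (i). If the point lies outside $W$, then $Z$ is not of kind (ii). The strata of kind (iii) contribute finitely many points, and those of kind (iv) supply the required curve over $K$. \qed

\section{Proof of Theorem~\ref{Th:B}}

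Over a field where $X$ has a rational point, projection from that point gives a dense set of points of degree at most $d-1$. So $\den(X)\leq d-1$. Put $u=d-n$ again. The rest of the proof takes four steps.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \emph{The points are collinear.} Suppose that, after enlarging $k$, the points of some degree $\delta\leq u$ are dense in $X$. Take their closure in $\Sym^\delta_0X$, choose a component whose cycles sweep out $X$, and let $Z$ be its smooth locus. Then $Z(k)$ is dense in $Z$, so $Z$ is geometrically integral. Some fibre of $I_Z\to Z$ is connected, so $Z$ is a moving family. By (BL) it is not of general type.

Since $u\geq12$, we have $\delta\leq u^2/12$, and Theorem~\ref{Th:D}(1) applies. It gives $e<u/3$. The concave function $e(u+1-2e)$ exceeds $u$ at $e=2$ and at $e=u/3$. Hence $e=1$ and $\delta\geq u-1$. In particular $\den(X)\geq u-1$.

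\item \emph{The lower bound.} Let $\ell$ be the line containing the generic cycle $\Gamma$, and write $X|_\ell=\Gamma+\Gamma'$. Then $\deg\Gamma'=d-\delta\leq n+1$. If a point of $\Gamma'$ were generic in $X$, specialising at the points of $Z(k)$ would give $\den(X)\leq n+1$. This is impossible, because $u-1\geq n+2$. So Lemma~\ref{lem:focal} gives $d-\delta\leq n$. Therefore $\den(X)\geq d-n$.

\item \emph{Necessity for surfaces.} Let $n=2$ and $\delta=d-2$. By step (2), the cycles $\Gamma'$ have degree two and are supported on a fixed, possibly reducible, curve $R\subset X$. By Lemma~\ref{lem:focal}, the lines $\ell$ sweep out a dense subset of $\mP^3$.

If $\Gamma'=2p$, then $\ell$ lies in the tangent plane at $p$, so $p$ is not constant. It describes a geometrically integral curve with infinitely many rational points. This curve has genus $\leq1$ by Faltings' theorem.

If $\Gamma'$ is reduced, it determines $\ell$. So the image of $Z$ in $\Sym^2R$ is a surface with dense rational points. Over $\bar k$ this surface is birational to $C\times C'$ or to $\Sym^2C$, where $C$ and $C'$ are components of $R$. In the first case both curves have genus $\leq1$. In the second, $C$ lies in no plane, since its secants are dense in $\mP^3$. Moreover $C$ has genus $\leq2$, since otherwise $\Sym^2C$ would be of general type.

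\item \emph{Sufficiency for surfaces.} The surface $X$ has finitely many lines, and its Gauss map is finite. In particular its plane sections are reduced, and only finitely many of them are unions of lines.

Let $C\subset X$ have genus $\leq1$. Here we use the construction of \cite{CZ}. Choose $K$ such that $C(K)$ is infinite. For $p\in C(K)$, a tangent line at $p$ which is defined over $K$ and not contained in $X$ cuts out a residual cycle of degree $d-2$. So every component of $X\cap T_pX$ other than a line carries infinitely many points of degree $\leq d-2$. As $p$ varies we obtain infinitely many such components, and these points are dense in $X$.

Now let $C\subset X$ have genus $2$ and lie in no plane. Then $\Sym^2C$ is birational to an abelian surface, so its rational points are dense over some finite extension $K$ \cite[Proposition~3.1]{HT}. The lines in the closure of the family of secants cover $\mP^3$. Hence the set of pairs $(\ell,x)$, with $\ell$ in this closure and $x\in(\ell\cap X)\setminus C$, has a component dominating $X$. A general point of $X$ lies on no line contained in $X$. So this component is generically finite over its image in the two-dimensional family of secants, and therefore dominates that family. The secants given by $K$-points of $\Sym^2C$ thus cut out a dense set of residual points, each of degree $\leq d-2$.

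In both cases $\den(X)\leq d-2$, and equality holds by step (2). \qed
\end{enumerate}

\begin{thebibliography}{BDELU}

\bibitem[AS]{AS} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem[BCD]{BCD} F.~Bastianelli, R.~Cortini and P.~De Poi, \emph{The gonality theorem of Noether for hypersurfaces}, J. Algebraic Geom. \textbf{23} (2014), 313--339.

\bibitem[BDELU]{BDELU} F.~Bastianelli, P.~De Poi, L.~Ein, R.~Lazarsfeld and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017), 2368--2393.

\bibitem[BGM]{BGM} A.~Bigatti, A.~V.~Geramita and J.~C.~Migliore, \emph{Geometric consequences of extremal behavior in a theorem of Macaulay}, Trans. Amer. Math. Soc. \textbf{346} (1994), 203--235.

\bibitem[CCR]{CCR} B.~Cadorel, F.~Campana and E.~Rousseau, \emph{Hyperbolicity and specialness of symmetric powers}, arXiv:2007.07572.

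\bibitem[CP]{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[CCPV]{CCPV} N.~Chen, B.~Church, H.~Pasten and I.~Vogt, \emph{Quadratic points on double planes}, arXiv:2511.01669.

\bibitem[CCZ]{CCZ} N.~Chen, B.~Church and J.~Zhao, \emph{Curves on complete intersections and measures of irrationality}, arXiv:2406.12101.

\bibitem[CZ]{CZ} P.~Corvaja and F.~Zucconi, \emph{Quartic surfaces, their bitangents and rational points}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023), Article 3.

\bibitem[DK]{DK} O.~Debarre and M.~Klassen, \emph{Points of low degree on smooth plane curves}, J. Reine Angew. Math. \textbf{446} (1994), 81--87.

\bibitem[De]{De} A.~Desai, \emph{On rational distance sets in Euclidean space}, arXiv:2612.20755.

\bibitem[HS]{HS} J.~Harris and J.~Silverman, \emph{Bielliptic curves and symmetric products}, Proc. Amer. Math. Soc. \textbf{112} (1991), 347--356.

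\bibitem[HT]{HT} B.~Hassett and Yu.~Tschinkel, \emph{Abelian fibrations and rational points on symmetric products}, Internat. J. Math. \textbf{11} (2000), 1163--1176.

\bibitem[Ka]{Ka} Y.~Kawamata, \emph{On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. \textbf{308} (1997), 491--505.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LP]{LP} A.~F.~Lopez and G.~P.~Pirola, \emph{On the curves through a general point of a smooth surface in $\mP^3$}, Math. Z. \textbf{219} (1995), 93--106.

\bibitem[Mi]{Mi} J.~C.~Migliore, \emph{The geometry of Hilbert functions}, arXiv:math/0502145.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

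\bibitem[SV]{SV} G.~Smith and I.~Vogt, \emph{Low degree points on curves}, Int. Math. Res. Not. (2022), no.~1, 422--445.

\end{thebibliography}

\end{document}
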